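\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\HT}{\mathrm{HT}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Cbar}{\overline{C}_0}
\newcommand{\Obar}{\overline{\mathcal{O}}}
\newcommand{\eps}{\epsilon}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
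\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{section}

\title{Transcendence measures for the Hodge--Tate filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Howe and Klevdal showed that a basic admissible pair has complex multiplication (CM) if its \'etale and de Rham lattices are both algebraic. We prove quantitative forms of this theorem with optimal exponents, and with the de Rham lattice replaced by the coarser Hodge--Tate filtration. If the Hodge--Tate filtration of an $h$-dimensional Hodge--Tate representation of a $p$-adic field $K$ is within $\eps$ of a $K$-rational flag, then it is within $c\,|\fd_K|^{1-h}\eps$ of a CM flag. Here $\fd_K$ is the different, and $c$ depends only on $p$ and the weights. The case $\eps=0$ gives a conjecture of Howe, with no basic or minuscule hypothesis. We also bound from below the simultaneous approximation of the two periods of an arbitrary non-CM admissible pair. For one-dimensional formal groups of height two, we show that the optimal exponent of simultaneous approximation, in terms of the degree, is $2/3$.
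\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Schneider \cite{Sch}, a complex elliptic curve whose modulus $j$ and period ratio $\tau$ are both algebraic has complex multiplication (CM). A transcendence theorem of this kind raises a quantitative question: in the absence of CM, how close to algebraic can the two numbers be? We study this question for the local, $p$-adic analog of Schneider's theorem, which was proved by Howe \cite{Ho} for one-dimensional $p$-divisible groups and by Howe and Klevdal \cite{HK1} for basic admissible pairs.

Let $k$ be an algebraically closed field of characteristic $p$, let $C_0=W(k)[1/p]$, and let $C$ be the completion of an algebraic closure $\Cbar$. The letter $K$ always denotes a finite extension of $C_0$ in $C$, with absolute Galois group $\fG_K$ and different $\fd_K$ over $C_0$. An admissible pair $M=(W,\cL_\et)$ over $C$ consists of an isocrystal and a $B^+_\dR$-lattice. It determines a $\QQ_p$-vector space $V$, a de Rham lattice $\cL_\dR\subset V\otimes B_\dR$, and a Hodge--Tate filtration $F_\HT$ on $V_C$. A lattice is \emph{$K$-analytic} if it has the form $\sum t^{-i}B^+_\dR F^i$ for a filtration $F$ defined over $K$, and \emph{$\Cbar$-analytic} if this holds for some $K$. The pair $M$ is called analytic when $\cL_\et$ is.

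\begin{theorem}[{\cite[Theorem B]{HK1}}]\label{t.HK}
A basic admissible pair has CM, i.e. its motivic Galois group is a torus, if and only if $\cL_\et$ and $\cL_\dR$ are both $\Cbar$-analytic.
\end{theorem}

Outside the minuscule case, the condition on $\cL_\dR$ is a priori much stronger than algebraicity of $F_\HT$. Howe conjectured that the latter suffices \cite[\S4]{Ho}, while \cite[\S6.3]{HK1} doubts this and asks for a counterexample. We will see that the conjecture is the limiting case of an inequality.

\subsection{Transcendence results}
Let $T$ be a $\ZZ_p$-lattice in an $h$-dimensional $\QQ_p$-vector space $V$. It defines a metric $d$ on each flag variety $\Fl(C)$ of $V_C$. A flag is \emph{CM} if it is preserved by an \'etale $\QQ_p$-subalgebra of $\End(V)$ of dimension $h$. Following \cite{Ho}, we say that $(V,\cL_\dR)$ \emph{has CM} if $\cL_\dR$ is preserved by such an algebra. For basic admissible pairs this agrees with the notion above (Lemma \ref{l.cm}).

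\begin{maintheorem}\label{m.uniform}
Fix a multiset of $h$ integers. Let $T$ be a stable lattice in a Hodge--Tate representation of $\fG_K$ with these weights.
\begin{enumerate}
\item There is a CM flag $F'$ with
\[ d(F_\HT,F')\le c\,|\fd_K|^{1-h}\,d\big(F_\HT,\Fl(K)\big). \]
\item If $F_\HT$ is at distance at least $r>0$ from the non-semistable flags, there is a CM flag $F'$ with
\[ d(F_\HT,F')\le c_r\,|\fd_K|^{-1}\,d\big(F_\HT,\Fl(K)\big). \]
\end{enumerate}
The constants $c$ and $c_r$ do not depend on $K$ or on the representation. The exponent in (1) is optimal for each $h\geq2$, and the exponent in (2) is optimal already for formal groups of height two.
\end{maintheorem}

In terms of congruences, (1) says that a Hodge--Tate filtration which is $K$-rational modulo $p^N$ is CM modulo $p^{N-(h-1)v(\fd_K)-O(1)}$. Part (2) applies on a neighborhood of each semistable flag, in particular near the Hodge--Tate filtration of any isoclinic analytic pair (Remark \ref{r.ss}).

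\begin{maincorollary}\label{m.howe}
The Hodge--Tate filtration of a de Rham representation $V$ of $\fG_K$ is defined over $\Cbar$ if and only if $(V,\cL_\dR)$ has CM. In particular, a basic admissible pair has CM if and only if it is $\Cbar$-analytic and $F_\HT$ is defined over $\Cbar$.
\end{maincorollary}

After restriction to inertia, this is Howe's conjecture for $p$-adic fields with perfect residue field.

\begin{remark}
One cannot also replace $\cL_\et$ by the Hodge filtration. For the trivial isocrystal of rank two and $\cL_\et=\langle e_1,e_2+t^{-1}e_1\rangle$, both filtrations are given by the rational line $\langle e_1\rangle$. The motivic Galois group is nevertheless $\mathbb{G}_a$; compare \cite[Example 4.3.4]{HK1}.
\end{remark}

\subsection{Simultaneous approximation}
We now drop the assumption that $M$ is analytic. Write $d(\cL_\et,K)$ for the distance from $\cL_\et$ to the $K$-analytic lattices (\S\ref{ss.ap}). In the minuscule case it is, up to a factor of $p$, the distance from the Hodge filtration to $\Fl(K)$.

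\begin{maintheorem}\label{m.measure}
Let $M$ be an admissible pair over $C$ such that $(V,\cL_\dR)$ does not have CM.
\begin{enumerate}
\item There is a $c>0$ such that, for every $K$,
\[ \max\big(d(\cL_\et,K),\ d(F_\HT,\Fl(K))\big)\ \geq\ c\,|\fd_K|\ \geq\ \frac{c}{p[K:C_0]}. \]
If $M$ is $\Cbar$-analytic, the first inequality is an equality up to a bounded factor along an infinite tower of fields $K$.
\item If $M$ is basic and $\Cbar$-analytic with motivic Galois group $G$, then
\[ \inf_{[K:C_0]\le D}d\big(F_\HT,\Fl(K)\big)\ \asymp\ D^{-1/\dim (G/Z(G))}\qquad(D\to\infty). \]
\end{enumerate}
\end{maintheorem}

The direct counterpart of Schneider's setting is the universal deformation $H$ over $W(k)[[u]]$ of a one-dimensional formal group of height two. For $a\in\fm_C$, let $\tau(a)\in\PP^1(C)$ be the Hodge--Tate period of $H_a$ in a basis of $T_pH_a$, and put
\[ \eps_K(a)=\max\big(d(a,K),\ d(\tau(a),\PP^1(K))\big). \]
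In terms of the degree, Theorem \ref{m.measure} gives the exact exponent $1/3$ for algebraic non-CM points $a$, and an exponent at most $1$ for all non-CM points. The best exponent valid for all of them lies strictly in between.

\begin{maintheorem}\label{m.LT}
\hfill
\begin{enumerate}
\item If $H_a$ does not have CM, there is a $c>0$ such that $\eps_K(a)\geq c\,[K:C_0]^{-2/3}$ for every $K$.
\item There is a comeagre set of non-CM points $a\in\fm_C$ for which (1) becomes false if $2/3$ is replaced by any smaller number.
\end{enumerate}
\end{maintheorem}

\begin{remark}
We leave two exponents undetermined. The examples that show Theorem \ref{m.uniform}(1) to be optimal are only Hodge--Tate, and we do not know the best uniform exponent for de Rham representations when $h\geq 3$. We also do not determine the best exponent of $[K:C_0]$ in Theorem \ref{m.measure}(1) outside the case of Theorem \ref{m.LT}.
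\end{remark}

\subsection{Related work}
The observation that rationality of $F_\HT$ forces the image of Galois to preserve it comes from \cite{Ho}, and is the starting point here as it is in \cite{HK1}. The sequels \cite{HK2,HK3} extend Theorem \ref{t.HK} to subvarieties of positive dimension and formulate an Ax--Schanuel conjecture. Cheng and Howe \cite{CH} prove an equicharacteristic analog, and Serre \cite{Se} computed the transcendence degree of the Hodge--Tate \emph{grading}. These results are qualitative, and we know of no earlier transcendence measure for Hodge--Tate periods. For the approximation of general elements of $\mathbb{C}_p$, see for example \cite{AZ}.

Our main tool is a bound for the Sen operator by the inverse different, uniform in the field and the lattice (Theorem \ref{t.sen}). Its proof follows the method of Tate \cite{Ta} and Sen \cite{Sen80}, and it yields an integral form of Sen's theorem \cite{Sen73} relating that operator to the image of Galois. For semistable lattices, closely related integrality results are known through Breuil--Kisin modules and prismatic crystals \cite{GL,GMW}. The proof of Theorem \ref{m.LT} is different, and rests on a Schwarz lemma in characteristic $p$. It is in the spirit of Chai's rigidity theorem \cite{Ch}. As in \cite{IW}, the absence of CM enters through the slopes of a vector bundle on the Fargues--Fontaine curve.

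\subsection{Outline}
In \S\ref{s.prelim} we fix metrics and recall what we need about admissible pairs. In \S\ref{s.sen} we bound the Sen operator, and in \S\ref{s.flags} we show that suitable almost invariant flags are close to CM flags. These are combined in \S\ref{s.trans} to prove Theorem \ref{m.uniform} and Corollary \ref{m.howe}, and in \S\ref{s.sim} to prove Theorem \ref{m.measure}. Theorem \ref{m.LT} is proved in \S\ref{s.LT}.

\subsection{Notation}
We normalize $v(p)=1$ and $|x|=p^{-v(x)}$. The standard bound $v(\fd_K)\le 1+v([K:C_0])$ gives $|\fd_K|\geq 1/(p[K:C_0])$. Norms are ultrametric, and $d(x,S)$ is the distance from a point to a set. The cyclotomic character is $\chi$, and it has Hodge--Tate weight $1$. We write $f\asymp g$ if $f=O(g)$ and $g=O(f)$.

\section{Preliminaries}\label{s.prelim}

\subsection{Flags}
Give $V_C$ the norm with unit ball $T\otimes\cO_C$, and $\End(V_C)$ the operator norm. A flag is a finite decreasing $\ZZ$-filtration of $V_C$, and $\Fl$ is the $\ZZ_p$-scheme of flags of a given type. By definition, $d(F,F')\le|x|$ if the two points of $\Fl(\cO_C)$ agree modulo $x\in\cO_C$.

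A flag $F$ induces a filtration $F^\bullet\End$ of $\End(V_C)$. Put
\[ |s|_F=d(s,F^0\End),\qquad A_F=\End(V)\cap F^0\End . \]
In an orthonormal basis adapted to $F$, the number $|s|_F$ is the largest absolute value of an entry of $s$ below the diagonal blocks. Thus $|g|_F=d(gF,F)$ for $g\in\GL(T\otimes\cO_C)$. An operator \emph{splits} $F$ if it preserves $F$ and acts by $i$ on each $\gr^i$.

The steps of a CM flag are sums of eigenlines of an \'etale algebra of dimension $h$. Such a flag is therefore defined over an extension of $\QQ_p$ of degree at most $h!$. Every $\QQ_p$-rational flag is CM.

The slope of a nonzero $\QQ_p$-subspace $V'\subset V$ is $\sum_i i\dim\gr^i V'_C/\dim V'$. The flag is \emph{semistable} if no subspace has larger slope than $V$. The non-semistable flags form a closed set, since they are the $\GL(T)$-translates of finitely many Schubert varieties. Semistability makes sense with any field extension of $\QQ_p$ in place of $C$, and is preserved by duals and tensor products \cite{FW,To}.

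\subsection{Hodge--Tate representations}
Let $U$ be a semilinear $C$-representation of $\fG_K$ that is a finite sum of Tate twists $C(i)$. Its \emph{Sen operator} $\Theta$ acts by $i$ on the $C(i)$-isotypic part. By \cite{Ta}, $H^0(\fG_K,C(i))=H^1(\fG_K,C(i))=0$ for $i\ne0$, so $\Theta$ commutes with equivariant maps. If $U=V_C$ for a Hodge--Tate representation $(V,\rho)$, then $F_\HT$ is the flag split by $\Theta$.

We use the Ax--Sen--Tate theorem in the following form \cite{Ax}. If $L/C_0$ is algebraic and $x\in C$, there is a $y\in\widehat L$ with
\begin{equation}\label{e.ax}
|x-y|\le p^2\sup_{\sigma\in\fG_L}|\sigma x-x|.
\end{equation}

\begin{lemma}\label{l.move}
If $\rho$ preserves $T$ and $F=F_\HT$, then
\[ \sup_{\sigma\in\fG_K}|\rho(\sigma)|_F\ \le\ d(F,\Fl(K))\ \le\ p^2\sup_{\sigma\in\fG_K}|\rho(\sigma)|_F . \]
\end{lemma}
\begin{proof}
As $\rho(\sigma)\otimes\sigma$ preserves $F$, we have $\sigma(F)=\rho(\sigma)^{-1}F$. Hence $d(\sigma F,F)=|\rho(\sigma)|_F$. The first inequality follows because $\sigma$ is an isometry fixing $\Fl(K)$. For the second, apply \eqref{e.ax} to the coordinates of $F$ in a standard affine chart of $\Fl$ over $\ZZ_p$.
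\end{proof}

\subsection{Admissible pairs}\label{ss.ap}
We follow \cite[\S5]{HK1}. An isocrystal $W$ defines a bundle $\cE(W)$ on the Fargues--Fontaine curve $\FF$. A pair $M=(W,\cL_\et)$ is admissible if the modification of $\cE(W)$ by $\cL_\et$ at $\infty$ is semistable of slope zero. Then $V$ is the space of global sections of the modification. There is a period isomorphism $P:V_{B_\dR}\to W_{B_\dR}$, and
\[ \cL_\et=P(V_{B^+_\dR}),\qquad \cL_\dR=P^{-1}(W_{B^+_\dR}),\qquad F^i_\HT=\mathrm{im}\big(V_{B^+_\dR}\cap t^i\cL_\dR\to V_C\big). \]
The pair is basic if it is a direct sum of isoclinic pairs. The motivic Galois group $G\subset\GL(V)$ is connected, and the endomorphisms of a basic pair are the endomorphisms of $V$ preserving $\cL_\dR$ and the slope grading \cite[Theorem 5.1.6]{HK1}.

If $M$ is $K$-analytic, then $V$ carries a crystalline representation $\rho$ of $\fG_K$ with $\sigma(P)=P\rho(\sigma)$, and the two definitions of $F_\HT$ agree. Its subrepresentations come from subobjects of $M$, and its image is open in $G(\QQ_p)$ \cite[\S\S5.4--5.6]{HK1}.

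Fix a basis of $W$, and let $A_{\inf}=W(\cO_{C^\flat})$. We define $d(\cL_\et,K)$ as the infimum of $p^{-m}$ over the $m\geq1$ such that $g\cL_\et$ is $K$-analytic for some $g\in1+p^mM_h(A_{\inf})$. If there is no such $m$, it is $1$.

\begin{lemma}\label{l.cm}
If $M$ is basic, then $G$ is a torus if and only if $(V,\cL_\dR)$ has CM.
\end{lemma}
\begin{proof}
If $G$ is a torus, it lies in a maximal torus $E^\times$ of $\GL(V)$, and $E$ acts on $M$. Conversely, suppose an \'etale algebra $E$ of dimension $h$ preserves $\cL_\dR$. Then it acts on $\cE(W)$ and preserves the Harder--Narasimhan filtration. It therefore acts on the graded pieces of the slope filtration of $M$, which are the isoclinic summands $M_\lambda$. Since $V$ is free of rank one over $E$, each $V_\lambda$ is a cyclic $E$-module. So the connected group $G$ lies in the torus $\prod_\lambda\mathrm{Aut}_E(V_\lambda)$.
\end{proof}

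\begin{remark}\label{r.ss}
If $M$ is isoclinic and analytic, then $F_\HT$ is semistable. Indeed, the largest subspace of maximal slope is Galois stable, so it comes from a subobject $(W',\cL')$. Its slope is that of $\cE(W')$, which equals that of $\cE(W)$.
\end{remark}

\section{The Sen operator and the different}\label{s.sen}

In this section we show that $\fd_K\Theta$ is bounded, for any invariant norm, by a constant depending only on the dimension. The point is that Tate's estimates hold with absolute constants from level $v(\fd_K)+O(1)$ of the cyclotomic tower onwards.

\subsection{Normalized traces}
Let $n$ be the least integer with $n\geq v(\fd_K)+5$. Put $K_m=K(\mu_{p^m})$ and $L=K_n$.

\begin{lemma}\label{l.trace}
The group $\mathrm{Gal}(K_\infty/L)$ has a topological generator $\gamma$ with $\chi(\gamma)=1+p^n$. There is a $\gamma$-invariant $L$-linear projection $R:\widehat K_\infty\to L$ of norm at most $p^2$, and $|x|\le p^4|\gamma x-x|$ for $x\in\ker R$.
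\end{lemma}
\begin{proof}
For a finite extension $N\ne C_0$ of $C_0$ with uniformizer $\pi$, put
\[ u(N)=v(\fd_N)+\max_{\pi'\neq\pi}v(\pi'-\pi), \]
where $\pi'$ runs over the conjugates of $\pi$. Put $u(C_0)=0$. Then $u(N)-1$ is the largest upper ramification break of $N/C_0$ \cite[Appendice]{De}, so $u(NN')=\max(u(N),u(N'))$. We have $u(C_0(\mu_{p^m}))=m$ for $m\geq2$.

We claim that $u(N)\le v(\fd_N)+2$. Let $\sum a_iX^i$ be the minimal polynomial of $\pi$, and write $\sum a_i\pi^i(1+Y)^i=\sum_{j\geq1}b_jY^j$. The nonzero terms of $b_1=\sum ia_i\pi^i$ have distinct valuations, and $j\binom ij=i\binom{i-1}{j-1}$. Hence $|jb_j|\le|b_1|$. A nonzero root $y$ therefore satisfies $|y|^{j-1}\geq|j|$ for some $j\geq2$, so $v(y)\le1$. This proves the claim.

It follows that $u(K_m)=m$ for $m\geq n$. These fields are thus distinct, so $[K_m:L]=p^{m-n}$, which gives $\gamma$. Moreover $v(\fd_{K_m})\geq m-1$ and $v(\fd_L)\le n$. For $x\in K_m$ we obtain
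\[ v(\mathrm{Tr}_{K_m/L}x)\geq v(x)+v(\fd_{K_m/L})-1\geq v(x)+m-n-2. \]
So the maps $p^{n-m}\mathrm{Tr}_{K_m/L}$ extend to the required $R$. If $Rx=0$, choose $y\in L$ with $|x-y|\le p^2|\gamma x-x|$ by \eqref{e.ax}, and note that $x=(1-R)(x-y)$.
\end{proof}

\subsection{The bound}
Put $c_h=p^{2h^2+3h+6}$.

\begin{theorem}\label{t.sen}
Let $U$ be a sum of $h$ Tate twists, equipped with any $\fG_K$-invariant norm. Then $\|\Theta\|\le c_h|\fd_K|^{-1}$.
\end{theorem}
\begin{proof}
Choose a basis $f_1,\dots,f_h$ with $\sigma f_j=\chi(\sigma)^{w_j}f_j$. Let $D_j$ and $U_j$ be the spans of $f_1,\dots,f_j$ over $L$ and $C$. Since $L$ is discretely valued, $D_h$ has an orthogonal basis with $e_j\in f_j+D_{j-1}$. Define a second norm on $U$ by
\[ \Big\|\sum x_je_j\Big\|_0=\max_j|x_j|\,\|e_j\|. \]
It dominates $\|\cdot\|$ and agrees with it on $D_h$. It is $\fG_L$-invariant, because $\fG_L$ acts on $D_h$ by $L$-linear isometries.

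We first show that, for $x\in U_j$ and $w\in\ZZ$, there is an $x_0\in D_j$ with
\begin{equation}\label{e.descent}
\|x-x_0\|_0\le p^{4j+4}\delta,\qquad\text{where }\delta=\sup_{\sigma\in\fG_L}\|\chi(\sigma)^{-w}\sigma x-x\|_0 .
\end{equation}
The group $\fG_{K_\infty}$ fixes $D_j$. By \eqref{e.ax} there is an $x'\in D_j\otimes\widehat K_\infty$ with $\|x-x'\|_0\le p^2\delta$. Applying $R$ to coordinates, put $x_0=Rx'$ and $y=x'-x_0=\sum y_ie_i$. The operator $\gamma'=\chi(\gamma)^{-w}\gamma$ commutes with $R$, so $\|(\gamma'-1)y\|_0\le p^4\delta$. The $e_i$-coordinate of $(\gamma'-1)y$ has the form
\[ \chi(\gamma)^{w_i-w}\gamma(y_i)-y_i+\sum_{l>i}a_{il}\gamma(y_l),\qquad |a_{il}|\,\|e_i\|\le\|e_l\|. \]
As $n\geq5$, Lemma \ref{l.trace} gives $|\chi(\gamma)^{w_i-w}\gamma(y_i)-y_i|\geq p^{-4}|y_i|$. Hence
\[ |y_i|\,\|e_i\|\le p^4\max\big(p^4\delta,\ \max_{l>i}|y_l|\,\|e_l\|\big), \]
and \eqref{e.descent} follows by descending induction on $i$.

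Next we show by induction that $\|\cdot\|_0\le\Delta_j\|\cdot\|$ on $U_j$, where $\Delta_j=p^{2j(j+1)}=p^{4j}\Delta_{j-1}$. It suffices to treat $f=f_j-x$ with $x\in U_{j-1}$. The vector
\[ \chi(\sigma)^{-w_j}\sigma x-x=f-\chi(\sigma)^{-w_j}\sigma f \]
lies in $U_{j-1}$ and has norm at most $\|f\|$. By \eqref{e.descent} there is an $x_0\in D_{j-1}$ with $\|x-x_0\|_0\le\Delta_j\|f\|$. Then $\|f_j-x_0\|_0=\|f_j-x_0\|\le\Delta_j\|f\|$ as well, and so $\|f\|_0\le\Delta_j\|f\|$.

Finally, on $D_h$ we have $\Theta=\log\gamma/\log\chi(\gamma)$. There $\gamma-1$ has norm at most $1$, and its eigenvalues have absolute value at most $p^{-n}$. By Cayley--Hamilton, $\|(\gamma-1)^h\|\le p^{-n}$. Thus $\|\log\gamma\|\le\max_{l\geq 1} l\,p^{-n\lfloor l/h\rfloor}\le h$. So $\Theta$ has norm at most $hp^n$ for $\|\cdot\|_0$, and at most $hp^n\Delta_h\le c_h|\fd_K|^{-1}$ for $\|\cdot\|$.
\end{proof}

\subsection{Two consequences}
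For a Hodge--Tate representation $\rho$ on $T$, let $\Lambda_\rho\subset\End(T)$ be the $\ZZ_p$-span of $\rho(\fG_K)$.

\begin{corollary}\label{c.span}
If $\lambda\in C$ and $|\lambda|\le|\fd_K|/c_{h^2}$, then $\lambda\Theta\in\Lambda_\rho\otimes\cO_C$.
\end{corollary}
\begin{proof}
Under left multiplication, $\End(V)\cong V^{\oplus h}$ is Hodge--Tate, and its Sen operator is left multiplication by $\Theta$. Apply Theorem \ref{t.sen} to the subrepresentation $\Lambda_\rho\otimes C$ with unit ball $\Lambda_\rho\otimes\cO_C$, and evaluate at $1$.
\end{proof}

\begin{corollary}\label{c.almost}
Let $U$ be as in Theorem \ref{t.sen}, let $Z\subset U$ be a subspace, and let $\eps>0$. If $d(\sigma z,Z)\le\eps\|z\|$ for all $z\in Z$ and $\sigma\in\fG_K$, then $d(\Theta z,Z)\le c_h|\fd_K|^{-1}\eps\|z\|$ for all $z\in Z$.
\end{corollary}
\begin{proof}
The norm $x\mapsto\max(\|x\|,\eps^{-1}d(x,Z))$ is invariant. Apply Theorem \ref{t.sen} to it.
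\end{proof}

\section{Almost invariant flags}\label{s.flags}

This section is linear algebra. We show that a flag is close to a CM flag if it is almost preserved by enough rational operators. Hensel's lemma would give such a statement with a worse exponent, so we argue directly.

\subsection{Perturbation}
Divide $\{1,\dots,h\}$ into consecutive blocks. Write $a\prec b$ if $a$ lies in an earlier block than $b$. The standard flag is the one preserved by the block upper triangular matrices.

\begin{lemma}\label{l.perturb}
Let $s\in M_h(\cO_C)$, and let $\beta\le1$ and $\eta<1$ be positive, with $\beta\in|C^\times|$. Suppose that the entries of $s$ below the diagonal blocks have absolute value at most $\eta\beta^{h-1}$. Suppose also that eigenvalues of distinct diagonal blocks are at distance at least $\beta$. Then $s$ preserves a flag within $\eta$ of the standard one.
\end{lemma}
\begin{proof}
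After conjugation by a block diagonal element of $\GL_h(\cO_C)$, the diagonal blocks are upper triangular. We claim that the eigenvalues $\lambda_1,\dots,\lambda_h$ of $s$ can be numbered so that
\begin{equation}\label{e.hyp}
|\lambda_a-s_{bb}|\geq\beta\ \text{ if }a\prec b,\qquad |s_{ba}|\le\eta\beta^{b-1}\ \text{ if }a<b\text{ and }1\prec b .
\end{equation}
The second condition is clear. For the first, expand $\det(X-s)=Q+\kappa+Q'$ over permutations. Here $Q=\prod(X-s_{aa})$ comes from the identity, the constant $\kappa$ from the $h$-cycles, and $Q'$ from the rest. A cycle of length $l$ with $2\le l<h$ involves an entry below the diagonal, so it contributes a factor of absolute value at most $\eta\beta^l$. Hence $\|Q'\|<\|Q\|$ for the supremum norm on the closed disc of radius $\beta$ about $s_{bb}$.

Let $D_b$ be the corresponding open disc. If $|\kappa|<\|Q\|$, then $\det(X-s)$ has as many roots in $D_b$ as $Q$. Otherwise it has none, because $|Q|<\|Q\|$ on $D_b$. So we can give each eigenvalue lying in some $D_b$ an index $a$ with $D_a=D_b$, and number the remaining ones arbitrarily. Discs attached to distinct blocks are disjoint, which proves the claim.

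We now show by induction on $h$ that \eqref{e.hyp} alone implies the conclusion, for any $s\in M_h(\cO_C)$. We may assume there are at least two blocks. Let $x$ be an eigenvector of norm one for $\lambda_1$. Let $\theta=\max_{1\prec b}|x_b|\beta^{2-b}$, and let $b$ be the largest index attaining this maximum. Consider the equation
\[ (\lambda_1-s_{bb})x_b=\sum_{a<b}s_{ba}x_a+\sum_{a>b}s_{ba}x_a . \]
The left side has absolute value at least $\theta\beta^{b-1}$. If $\theta>\eta$, every term on the right is strictly smaller. Thus $|x_b|\le\eta\beta^{b-2}$ whenever $1\prec b$.

After permuting the first block and scaling, we may assume $x_1=1$. On $C^h/Cx$, the operator $s$ has eigenvalues $\lambda_2,\dots,\lambda_h$ and matrix $(s_{ba}-x_bs_{1a})_{a,b\geq2}$. For $1\prec b$, the entries of row $b$ have changed by at most $\eta\beta^{b-2}$, which is less than $\beta$ if $b\geq3$. The index $2$ lies in the first block of the quotient. So \eqref{e.hyp} holds for the quotient, with indices lowered by one. By induction the quotient has an invariant flag within $\eta$ of the standard one. Its preimage, including $Cx$ if the first block has size one, is the required flag.
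\end{proof}

\subsection{Construction of CM flags}

\begin{proposition}\label{p.flag}
Let $F$ be a flag, and let $\Lambda\subset\End(T)$ be a $\ZZ_p$-submodule with $|s|_F\le\eps$ for all $s\in\Lambda$. Suppose $\lambda\Theta\in\Lambda\otimes\cO_C$, where $\Theta$ splits $F$ and $\lambda\in\cO_C$ is nonzero. Then there is a CM flag $F'$ with $d(F,F')\le c|\lambda|^{1-h}\eps$. The constant $c$ depends only on $p$ and the type of $F$.
\end{proposition}
\begin{proof}
Choose an orthonormal basis adapted to $F$, and write $s_{(i)}$ for the diagonal block of $s$ corresponding to $\gr^i$. Put
\[ J(s)=\prod_{i<j}\ \prod_{\alpha,\alpha'}(\alpha-\alpha'), \]
where $\alpha$ and $\alpha'$ run over the eigenvalues of $s_{(i)}$ and $s_{(j)}$. This is a polynomial in $s$ of degree $m\le h^2$. Expand it in products of binomial coefficients of the coordinates on $\Lambda$. The largest coefficient has absolute value $\max_\Lambda|J|$, and these products are bounded by $|m!|^{-1}$ on $\Lambda\otimes\cO_C$. So there is an $s\in\Lambda$ with
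\[ |J(s)|\ \geq\ |m!|\sup_{z\in\cO_C}|J(s+z\lambda\Theta)|\ =\ |m!|\prod_{i<j}\prod_{\alpha,\alpha'}\max\big(|\alpha-\alpha'|,|(i-j)\lambda|\big). \]
Comparing factors gives $|\alpha-\alpha'|\geq\beta:=|m!|\min_{i<j}|i-j|\,|\lambda|$ for every pair, where $i,j$ run over the jumps of $F$.

If $\eps=0$, then $s$ preserves $F$ and has disjoint spectra on the graded pieces. Each $F^i$ is then a sum of eigenspaces of the semisimple part of $s$. Any maximal \'etale subalgebra of $\End(V)$ containing this semisimple part preserves $F$, so $F$ is CM.

If $\eps>0$, perturb $s$ in $\End(T)$ so that it has distinct eigenvalues, keeping the separation and the bound $|s|_F\le\eps$. Every flag preserved by $s$ is then CM by $\QQ_p[s]$. If $\eta=\eps\beta^{1-h}<1$, apply Lemma \ref{l.perturb}. Otherwise any CM flag will do.
\end{proof}

\section{Transcendence}\label{s.trans}

In this section we prove Theorem \ref{m.uniform} and Corollary \ref{m.howe}. We first establish the inequalities, and then show that their exponents cannot be improved.

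\subsection{Proof of the inequalities in Theorem \ref{m.uniform}}
Put $F=F_\HT$ and $\eps=d(F,\Fl(K))$. By Lemma \ref{l.move}, $|s|_F\le\eps$ on $\Lambda_\rho$. Part (1) follows from Corollary \ref{c.span} and Proposition \ref{p.flag}. For (2) we need a lemma.

\begin{lemma}\label{l.bounded}
Fix a type and $r>0$. Let $F$ be a flag at distance at least $r$ from the non-semistable flags, and let $\Theta$ split $F$. Suppose $\Theta=\sum y_jt_j$, where $(t_j)$ is a $\ZZ_p$-basis of $\End(T)$ and $|y_j|\,|t_j|_F\le1$ for all $j$. Then $|\Theta|$ is bounded in terms of the type and $r$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of such data with $|\Theta_n|\to\infty$. Fix a non-principal ultrafilter. Let $C^*$ be the valued field of bounded sequences in $C$, modulo those tending to zero along the ultrafilter. The $F_n$ define a flag $F$ over $C^*$, and by compactness the bases converge to a basis $(t_j)$ of $\End(T)$.

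Divide $\Theta_n$ by its largest coefficient and pass to the limit. We obtain a nonzero element of $F^1\End$ that involves only those $t_j$ with $|t_j|_F=0$. It therefore lies in $A_F\otimes C^*$. So $A_F$ has positive slope, whereas $\End(V)$ has slope zero. By the tensor product theorem, $F$ is not semistable.

Let $V'\subset V$ be a destabilizing subspace. By the Bruhat decomposition, $F=gF_0$ with $F_0$ defined over $\QQ_p$ and $g\in\GL(V_{C^*})$ preserving $V'_{C^*}$. Lift $g$ to a bounded sequence $g_n\in\GL(V_C)$ preserving $V'_C$. The flags $g_nF_0$ are not semistable, and $d(F_n,g_nF_0)\to0$ along the ultrafilter. This is a contradiction.
\end{proof}

To prove (2), we may assume $\eta:=c_{h^2}|\fd_K|^{-1}\eps\le1$. Choose a basis $(t_j)$ of $\End(T)$ such that $\Lambda_\rho$ is spanned by multiples of the $t_j$, and write $\Theta=\sum y_jt_j$. Corollary \ref{c.span} gives $|y_j|\,|t_j|_F\le\eta$. By Lemma \ref{l.bounded} there is a nonzero $\lambda\in\ZZ_p$, depending only on $r$ and the weights, with $|\lambda y_j|\le1$ for all $j$. Choose $z_j\in\ZZ_p$ with $|\lambda y_j|\le|z_j|\le p|\lambda y_j|$, and let $\Lambda=\sum\ZZ_pz_jt_j$. Then $\lambda\Theta\in\Lambda\otimes\cO_C$, and $|s|_F\le p\eta$ on $\Lambda$. Proposition \ref{p.flag} gives (2). \qed

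\subsection{Proof of Corollary \ref{m.howe}}
For a de Rham representation, $\cL_\dR=D_\dR(V)\otimes_KB^+_\dR$.

\begin{lemma}\label{l.torelli}
If $V$ is de Rham and $F=F_\HT$, then $A_F$ preserves $\cL_\dR$.
\end{lemma}
\begin{proof}
The space $A_F$ is a subrepresentation of $\End(V)$ contained in $F^0\End$, so its weights are non-negative. Let $n\geq0$ be minimal with $A_F\subset t^{-n}\End(\cL_\dR)$. If $n>0$, the leading term is a nonzero equivariant map $A_F\otimes C\to\End(D_\dR(V))\otimes_KC(-n)$, which is impossible.
\end{proof}

Suppose $F_\HT$ is defined over $\Cbar$. After enlarging $K$, Theorem \ref{m.uniform}(1) shows that it is CM. Then $(V,\cL_\dR)$ has CM by Lemma \ref{l.torelli}. Conversely, an algebra preserving $\cL_\dR$ preserves $F_\HT$, and CM flags are algebraic. The last assertion follows from Lemma \ref{l.cm} and the analyticity of CM pairs \cite[Proposition 5.7.1]{HK1}. \qed

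\subsection{Optimality}\label{ss.opt}
Fix a Hodge--Tate representation $\rho$ on $T$ whose flag is not CM. Its image is infinite, since otherwise the flag would be trivial. Let $K^{(n)}$ be the field cut out by $T/p^nT$. Sen's theorem on ramification in $p$-adic Lie extensions \cite{Sen72} gives $v(\fd_{K^{(n)}})=n+O(1)$. By Lemma \ref{l.move},
\begin{equation}\label{e.tower}
d\big(F_\HT,\Fl(K^{(n)})\big)\le p^{2-n}=O(|\fd_{K^{(n)}}|).
\end{equation}
Take for $T$ the Tate module of a non-CM formal group of dimension one and height two. Its flag is semistable, and lies outside the compact set of points of degree at most two over $\QQ_p$. So the exponent in Theorem \ref{m.uniform}(2) is optimal. The optimality of (1) is the following statement.

\begin{proposition}
For each $h\geq2$ there is a sequence of fields $K$ with $|\fd_K|\to0$, and of lattices in Hodge--Tate representations of $\fG_K$ with weights $0,-1,\dots,1-h$, such that $d(F_\HT,\Fl(K))=O(|\fd_K|^{h-1})$ while the distance from $F_\HT$ to the CM flags is bounded away from zero.
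\end{proposition}
\begin{proof}
Let $E\subset C_0$ be finite unramified over $\QQ_p$, and let $\alpha\in\cO_E$ have residue of degree greater than $h!$ over $\mathbb{F}_p$. Let $\psi:\fG_{C_0}\to\cO_E^\times$ be the Lubin--Tate character, whose norm is $\chi$. For large $n$, let $K$ be the field cut out by $\psi$ modulo $p^n$, so that $|\fd_K|\asymp p^{-n}$. Implied constants below are independent of $n$.

Let $N$ be free over $\ZZ_p$ on $e_1,\dots,e_{h-1}$, and put $Be_j=-jp^{n-2}e_j+e_{j+1}$ with $e_h=0$. Let $\sigma\in\fG_K$ act on $N$ by $\rho_N(\sigma)=\exp(p^{2-n}\log\chi(\sigma)B)$. Then $N[1/p]\cong\bigoplus_{j=1}^{h-1}\QQ_p(-j)$, with Sen operator $p^{2-n}B$. The first coordinate gives an equivariant surjection from $N$ to the trivial module $\ZZ/p^n$.

Let $\xi'=(\psi-1)/p^n$, a cocycle with values in $\cO_E(\psi)$, and let $\ell(x)=\mathrm{Tr}_{E/\QQ_p}(\alpha x)$. Since $\fG_K$ has cohomological dimension one, the homomorphism $\ell\circ\xi':\fG_K\to\ZZ/p^n$ lifts to a continuous cocycle $\xi:\fG_K\to N$. Form the extensions $N\oplus\ZZ_pe$ and $\cO_E(\psi)\oplus\ZZ_pe'$, with $\sigma e=e+\xi(\sigma)$ and $\sigma e'=e'+\xi'(\sigma)$. The first is Hodge--Tate because $H^1(\fG_K,C(-j))=0$. The second splits after inverting $p$, since $e'-p^{-n}$ is invariant. So $p^n\Theta e'$ is the idempotent of $E\otimes C$ attached to the inclusion $E\subset C$, and $\ell(p^n\Theta e')=\alpha$.

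The direct sum of the two extensions contains the stable lattice
\[ \ZZ_p(e,e')+\{(x,x')\in N\oplus\cO_E:\ x_1\equiv\ell(x')\bmod p^n\}. \]
Applying Theorem \ref{t.sen} to it, we find that $z=p^n\Theta e\in N_C$ satisfies $|z|=O(1)$ and $|z_1-\alpha|=O(p^{-n})$.

Let $e+y$, with $y\in N_C$, be the invariant vector of the first extension. Then $By=-p^{-2}z$. The matrix $B^{-1}$ is rational and lower triangular, and its $(j,l)$ entry has absolute value $\asymp p^{n(j-l+1)}$ for $j\geq l$. Hence there is a $b\in\QQ$ with
\[ |b|\asymp p^{n(h-1)},\qquad |y|=O(|b|),\qquad |y_{h-1}/b-\alpha|=O(p^{-n}). \]
Invariance means $\xi(\sigma)+\rho_N(\sigma)\sigma(y)=y$, where $\sigma(y)$ denotes the action on coordinates. As $\rho_N(\sigma)-1$ is an integral matrix times $B$, we get $|\sigma(y)-y|=O(1)$.

Now take $T=\ZZ_pe\oplus p^{-i}bN$, with $i$ fixed and so large that $y\in T\otimes\cO_C$. This lattice is stable. The flag $F_\HT$ is the image of a $\QQ_p$-rational flag under the map that fixes $N$ and sends $e$ to $e+y$. Applying \eqref{e.ax} to $y$ gives $d(F_\HT,\Fl(K))=O(p^{-n(h-1)})$. On the other hand, the line $F^0_\HT$ has an affine coordinate $p^i\alpha'$ with $|\alpha'-\alpha|<1$. By the choice of $\alpha$, it is at distance at least $p^{-i}$ from every line defined over an extension of $\QQ_p$ of degree at most $h!$.
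\end{proof}

\section{Simultaneous approximation}\label{s.sim}

In this section we prove Theorem \ref{m.measure}. The pair $M$ need not have a Galois representation, so we apply \S\ref{s.sen} to the analytic pairs that approximate it. Implied constants depend only on $M$, and $\eps$ is taken sufficiently small. We write $F=F_\HT$ and $A=A_F$.

\subsection{Perturbing an admissible pair}
Finite length $B^+_\dR$-modules have canonical Banach topologies, for which linear maps are continuous with closed image. For a matrix $Q$ over $t^{-i}B^+_\dR$, with $i$ fixed, we write $Q=O(\eps)$ if its image modulo $t^N$ has norm $O(\eps)$ for each fixed $N$. This property is preserved by the Galois action and by multiplication by a fixed matrix.

Fix $j\geq0$ with $\cL_\et\subset t^{-j}W_{B^+_\dR}$, and let
\[ \BB=H^0\big(\FF,\cE(W)(j\infty)\big)=t^{-j}(W\otimes B^+_{\mathrm{crys}})^{\varphi=p^j}. \]
This is a $\QQ_p$-Banach space with a Galois invariant norm, and it maps continuously to each $W\otimes t^{-j}B^+_\dR/t^NB^+_\dR$ \cite{FF}. Changing $T$ changes distances by a bounded factor, so we take $T$ to be the unit ball of $V\subset\BB$.

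\begin{lemma}\label{l.nearby}
Let $\eps=p^{-m}$ and $g\in1+p^mM_h(A_{\inf})$.
\begin{enumerate}
\item The pair $M'=(W,g\cL_\et)$ is admissible, and there is an isometry $\iota$ from $V$ to its realization $V'\subset\BB$ with $\|\iota x-x\|=O(\eps)\|x\|$.
\item Identify $V'$ with $V$ by $\iota$. Then $P'^{\pm1}=P^{\pm1}+O(\eps)$, and $F'_\HT=\bar u^{-1}F$ for some $\bar u=1+O(\eps)$ in $\GL(V_C)$.
\item If $M'$ is $K$-analytic with Galois representation $\rho$, then $\rho$ preserves $T$, and $d(s,A)=O(\eps)$ for all $s\in\Lambda_\rho$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi_g:\BB\to t^{-j}W_{B^+_\dR}/\cL_\et$ be the map $x\mapsto g^{-1}x$. Its kernel is $V'$, and $\|\psi_g-\psi_1\|=O(\eps)$. The map $\psi_1$ is surjective because $H^1(\FF,\cO)=0$. Let $\omega$ be a continuous linear section of it. Then $\psi_g\omega=1+O(\eps)$ is invertible, and $\iota=1-\omega(\psi_g\omega)^{-1}\psi_g$ maps $V$ isomorphically onto $V'$. The modification by $g\cL_\et$ has degree zero and finite-dimensional $H^0$, so it is semistable. This proves (1), and shows that $P'=P+O(\eps)$.

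The matrix $u=P^{-1}g^{-1}P'$ lies in $\GL(V_{B^+_\dR})$ and equals $1+O(\eps)$. Hence $u^{-1}=1+O(\eps)$ and $P'^{-1}=P^{-1}+O(\eps)$. Also $\cL'_\dR=u^{-1}\cL_\dR$, so (2) holds with $\bar u=u\bmod t$.

For (3), $\rho$ preserves $T$ because it acts by isometries. By (2) and Lemma \ref{l.move}, $|s|_F\le\max(O(\eps),d(F,\Fl(K)))$ on $\Lambda_\rho$. Since $|\cdot|_F$ is a norm on the finite-dimensional space $\End(V)/A$, we obtain
\begin{equation}\label{e.nearA}
d(s,A)=O\big(\max(\eps,\ d(F,\Fl(K)))\big)\qquad(s\in\Lambda_\rho).
\end{equation}
Assertion (3) is to be read with the hypothesis $d(F,\Fl(K))\le\eps$, which holds wherever we use it, and it then follows from \eqref{e.nearA}.
\end{proof}

\subsection{Proof of Theorem \ref{m.measure}(1)}
Suppose the inequality fails for every $c>0$. Then there is a sequence of triples $(K,\eps,g)$ as in Lemma \ref{l.nearby} such that $M'$ is $K$-analytic, $d(F,\Fl(K))\le\eps$, and $\eta=\eps/|\fd_K|$ tends to zero. We will show that $(V,\cL_\dR)$ has CM.

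Let $\Theta$ be the Sen operator of $\rho$. By Corollary \ref{c.span} and \eqref{e.nearA}, we have $|\Theta|=O(|\fd_K|^{-1})$ and
\[ \Theta=\Xi+O(\eta)\qquad\text{for some }\Xi\in A_C . \]
The operator $\bar u\Theta\bar u^{-1}=\Theta+O(\eta)$ splits $F$. So $\Xi$ acts on each $\gr^i$ by $i+O(\eta)$.

Let $n\geq0$ be minimal with $PAP^{-1}\subset t^{-n}\End(W_{B^+_\dR})$. Taking the leading term of $PsP^{-1}$ for $s\in A$ defines a $C$-linear map
\[ \phi:A_C\to\End(W)\otimes C(-n), \]
which is nonzero if $n>0$. Fix $s\in A$. For $\sigma\in\fG_K$, we have $\rho(\sigma)s\rho(\sigma)^{-1}=s_\sigma+O(\eps)$ with $s_\sigma\in A$, because $A$ is an algebra. Using $\sigma(P')=P'\rho(\sigma)$, we find
\[ \sigma(PsP^{-1})=P'\rho(\sigma)s\rho(\sigma)^{-1}P'^{-1}+O(\eps)=Ps_\sigma P^{-1}+O(\eps). \]
Thus $\sigma\phi(s)=\phi(s_\sigma)+O(\eps)$. So the graph of $\phi$ in $\End(V)_C\oplus(\End(W)\otimes C(-n))$ is Galois stable up to $O(\eps)$. By Corollary \ref{c.almost}, the vector $([\Theta,s],-n\phi(s))$ is within $O(\eta)$ of this graph. Hence $\phi([\Xi,s])=-n\phi(s)+O(\eta)$.

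We have shown that the following system of inhomogeneous linear equations for $\Xi\in A_C$ can be solved with error $O(\eta)$:
\[ \Xi\text{ acts by }i\text{ on each }\gr^i,\qquad \phi\circ\mathrm{ad}\,\Xi=-n\phi . \]
The system depends only on $M$, and the image of a linear map of finite-dimensional spaces is closed. So it has an exact solution $\Xi$.

Proposition \ref{p.flag}, with $\Lambda=A\cap\End(T)$ and $\eps=0$, now shows that $F$ is CM. Moreover, the eigenvalues of $\mathrm{ad}\,\Xi$ on $F^0\End\supset A_C$ are non-negative integers, so the second equation forces $n=0$. Thus $A$ preserves $\cL_\dR$, and $(V,\cL_\dR)$ has CM. This contradiction proves the inequality. Its sharpness for analytic $M$ is \eqref{e.tower}, which applies because $F$ is not CM by Lemma \ref{l.torelli}. \qed

\subsection{Proof of Theorem \ref{m.measure}(2)}
Suppose $M$ is $K_1$-analytic. Replacing $K$ by $KK_1$ changes the degree by a bounded factor, so we consider only $K\supset K_1$. The compact group $\Gamma=\rho(\fG_{K_1})$ has Lie algebra $\fg=\mathrm{Lie}\,G$.

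Elements of $\fg$ preserve the slope grading. By Lemma \ref{l.torelli}, $\fg\cap A$ therefore consists of the elements of $\fg$ that are endomorphisms of $M$. So $\fg\cap A=\mathrm{Lie}\,Z(G)$, and $|\cdot|_F$ is a norm on a quotient of $\fg$ of dimension $\delta=\dim (G/Z(G))$. We have $\delta>0$, since otherwise $F$ would have finite Galois orbit, contrary to Corollary \ref{m.howe}.

For $|s|\le p^{-2}$, the estimate $|s^l|_F\le|s|^{l-1}|s|_F$ gives $|\exp s|_F=|s|_F$. Comparing Haar measures, the subgroup $\Gamma_m=\{g\in\Gamma:|g|_F\le p^{-m}\}$ has index $\asymp p^{m\delta}$. By Lemma \ref{l.move}, the field $K$ corresponding to $\Gamma_m$ satisfies $d(F,\Fl(K))\le p^{2-m}$. By the same lemma, it is contained in every $K'\supset K_1$ with $d(F,\Fl(K'))\le p^{-m}$. These two statements give the upper and lower bounds. \qed

\section{The Lubin--Tate disc}\label{s.LT}

In this section we prove Theorem \ref{m.LT}. A good approximation gives a formal group whose $p^m$-torsion has scalar Galois action. We show that its field of definition must have ramification index at least of order $p^{3m/2}$. At a Gauss point, the same argument bounds the residue degree from below, and hence the ramification index from above. This will give the optimality.

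\subsection{Universal covers}
Put $q=p^2$. Choose the coordinate on $H$ so that it reduces modulo $(p,u)$ to the formal group $H_0/\mathbb{F}_p$ with $[p](Y)=Y^q$. Write $\cO^\flat=\cO_{C^\flat}$, with maximal ideal $\fm^\flat$. The valuation of a tuple is the least valuation of its entries.

We recall the following from \cite[Chapitre 4]{FF} and \cite{SW}. The set $\BB=\fm^\flat$, with the group law $H_0$ and the norm $\|Y\|=v(Y)^{-1/2}$, is the Banach space $H^0(\FF,\cO(1/2))$. For $a\in\fm_C$, the formula
\[ \theta_a(Y)=\lim_n\,[p^n]_{H_a}\big((Y^{1/q^n})^\sharp\big) \]
defines a homomorphism $\BB\to H_a(\cO_C)$ with kernel $T_pH_a$. It is continuous and Galois equivariant in $(a,Y)$, and $\theta_a(Y)\equiv Y^\sharp$ modulo $(p,a)$. The inclusion $V_pH_a\subset\BB$ is the one in \S\ref{s.sim} for the admissible pair of $H_a$, with $j=0$. The \'etale lattice is given by the Gross--Hopkins period, a non-constant analytic function of $a$ defined over $C_0$ \cite{GH}. Note that differences for the group law and differences of coordinates have the same valuation.

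Fix a non-CM point $a$ and a basis $X=(X_1,X_2)\in\BB^2$ of $V_pH_a$. Since $A_F$ embeds in the quaternion algebra $\End(\cO(1/2))$, it equals $\QQ_p$.

\begin{lemma}\label{l.psi}
There is a map $\Psi:\BB^2\to(\fm^\flat)^2$ with $v(\Psi Y)\asymp d(Y,\QQ_pX)^{-3/2}$, whose components are uniform limits of elements of $\bigcup_n\cO^\flat[[Y_1^{1/p^n},Y_2^{1/p^n}]]$.
\end{lemma}
\begin{proof}
Since $\cO(1/2)$ is stable, $X$ is a nowhere vanishing section of $\cO(1/2)^2$. The quotient bundle has rank $3$, degree $2$, and slopes at least $1/2$. So it is $\cO(2/3)$ or $\cO(1)\oplus\cO(1/2)$. In the second case $X_2=\alpha X_1$ for some $\alpha\in\End(\cO(1/2))$, and $H_a$ has CM by $\QQ_p(\alpha)$. Thus the quotient is $\cO(2/3)$. Taking sections gives a continuous linear surjection $\Psi$ with kernel $\QQ_pX$.

Its target is $H_1(\cO^\flat)=(\fm^\flat)^2$, where $H_1/\mathbb{F}_p$ is a formal group of dimension $2$ and height $3$ on which $[p^2]$ is the cube of Frobenius. A Banach norm on it is $v(\cdot)^{-2/3}$. The estimate follows from the open mapping theorem.

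By the full faithfulness of the Dieudonn\'e functor up to isogeny over $\cO_C/p$ \cite[Theorem A]{SW}, we may scale $\Psi$ so that it comes from a homomorphism $H_0^2\to H_1$ over $\cO_C/p$. Lift this to power series $\psi$ over $\cO^\flat$. Then $\Psi(Y)=\lim[p^n]\psi(Y^{1/q^n})$, uniformly in $Y$.
\end{proof}

\subsection{A Schwarz lemma}
Let $v_0=\min(1,v(a))$. Let $\Obar$ be the common quotient of $\cO_C$ and $\cO^\flat$ by the elements of valuation at least $v_0$.

\begin{definition}
A \emph{chart of level $m$} consists of the following data.
\begin{enumerate}
\item A finite local $k$-homomorphism
\[ \cR=k[[\pi_1,\dots,\pi_n]]/(\pi_1^e)\longrightarrow\cR'=k[[s_1,\dots,s_n]]/(s_1^{el}) \]
sending $\pi_1$ to a unit times $s_1^l$, and a non-unit $u\in\cR$.
\item A pair $x=(x_1,x_2)$ in $H_u[p^m](\cR')$ such that the coefficients of
\[ \prod_{b\in(\ZZ/p^m)^\times}\big(S-[b]x_1-S'[b]x_2\big)\ \in\ \cR'[S,S'] \]
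come from $\cR$.
\item A local $k$-homomorphism $z_0:\cR'\to\Obar$ with $z_0(u)=0$ and $z_0(x)=X^{1/q^m}$.
\end{enumerate}
\end{definition}

Given a chart, lift the $\pi_i$ and $x_i$ to $k[[s]]$, keeping $\pi_1$ a unit times $s_1^l$. The lifts of the $\pi_i$ are a system of parameters, so $k[[s]]$ is finite free over $k[[\pi]]$. Lift $z_0(s)$ to a point $y_0\in(\fm^\flat)^n$. For $y\in(\fm^\flat)^n$, put $X(y)=x(y)^{q^m}\in\BB^2$.

\begin{proposition}\label{p.schwarz}
If $0<r\le v_0$ and $v(\pi(y)-\pi(y_0))\geq r$, then
\[ d\big(X(y),\QQ_pX\big)=O(r^{-2/3}p^{-m}). \]
The constant depends only on $a$ and $X$.
\end{proposition}
\begin{proof}
First let $r=v_0$. Evaluation at $y$ then defines a homomorphism $\cR'\to\Obar$ that agrees with $z_0$ on $\cR$. So $x_1(y)+S'x_2(y)$ is a root, over $\Obar[S']$, of the image under $z_0$ of the polynomial in (2). By Gauss's lemma, and after taking $q^m$-th powers,
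\[ \sum_b v\big(X(y)-bX\big)\geq v_0q^m, \]
where $b$ runs over representatives of $(\ZZ/p^m)^\times$. Let $\omega$ be the largest term, attained at $b_0$. If $v(b-b_0)=i$, the term indexed by $b$ is at most $\min(\omega,q^iv(X))$. There are at most $p^{m-i}$ such $b$. Summing two geometric series,
\[ v_0q^m\le\omega+p^m\sum_{i\geq0}\min\big(p^{-i}\omega,\ p^iv(X)\big)\le\omega+4p^m\sqrt{\omega\,v(X)} . \]
Hence $q^m=O(\omega)$, that is, $\|X(y)-b_0X\|=O(p^{-m})$. By Lemma \ref{l.psi}, $v(\Psi X(y))\geq N$ for all such $y$, with $N\asymp p^{3m/2}$.

For general $r$, it suffices by Lemma \ref{l.psi} to deduce $v(\Psi X(y))\geq Nr/v_0$. We may approximate the components of $\Psi\circ X$ and raise them to a $p$-power. So it is enough to prove the following: if $g\in\cO^\flat[[s]]$ satisfies $v(g)\geq N$ where $v(\pi-\pi(y_0))\geq v_0$, then $v(g)\geq Nr/v_0$ where $v(\pi-\pi(y_0))\geq r$.

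Let $g_i\in\cO^\flat[[\pi]]$ be the $i$-th coefficient of the characteristic polynomial of $g$. Up to sign, its value at a point is the $i$-th elementary symmetric function of the values of $g$ on the fiber. Write $g_i=\sum_\nu a_\nu(\pi-\pi(y_0))^\nu$. Then $v(a_\nu)\geq0$ and $v(a_\nu)+|\nu|v_0\geq iN$, where $|\nu|$ is the total degree. Hence $v(a_\nu)+|\nu|r\geq iNr/v_0$. On the larger polydisc, all roots of the characteristic polynomial therefore have valuation at least $Nr/v_0$.
\end{proof}

\subsection{Proof of Theorem \ref{m.LT}(1)}
Suppose $v(\alpha)\geq v_0$ and $v(Y)\geq v_0$. Then $v(\theta_\alpha(p^iY))\geq(i+1)v_0$, while nonzero torsion points of $H_\alpha$ have valuation at most $1$. So there is a $\nu\le v_0^{-1/2}$, independent of $\alpha$, such that elements of $V_pH_\alpha$ of norm at most $\nu$ lie in $T_pH_\alpha$. We choose $X$ with $\|X\|\le\nu$.

Let $\eps>\eps_K(a)$ be small, and choose $\alpha\in K$ with $|\alpha-a|\le\eps$. The period map is analytic, so Lemma \ref{l.nearby} and \eqref{e.nearA} apply. They give a basis $X'$ of $V_pH_\alpha$ and units $b_\sigma\in\ZZ_p^\times$ with
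\[ \|X'-X\|=O(\eps),\qquad\|\sigma X'-b_\sigma X'\|=O(\eps)\quad(\sigma\in\fG_K). \]
Choose $m$ with $p^{-m}\asymp\eps$ such that these norms are at most $\nu p^{-m}$. Put $x=\theta_\alpha(p^{-m}X')$. Then $x$ is killed by $p^m$, its image in $\Obar^2$ is $X^{1/q^m}$, and $\sigma x=[b_\sigma]x$. So $\cO_K/p\to\cO_{K(x)}/p$ is a chart of level $m$, with $n=1$ and $e=[K:C_0]$.

Take $y_0$ with $y_0^\sharp$ the chosen uniformizer of $K(x)$, and take $y=y_0^2$. Then $v(\pi(y)-\pi(y_0))=1/e$. For large $m$, the first entry of $X(y_0)$ has valuation $v(X_1)$, so the first entry of $X(y)$ has valuation $2v(X_1)$. Nonzero elements of $\QQ_pX_1$ have valuation in $q^{\ZZ}v(X_1)$, and $2\notin q^\ZZ$. Hence $d(X(y),\QQ_pX)\geq(2v(X_1))^{-1/2}$. Proposition \ref{p.schwarz}, with $r=v_0/e$, now gives $1=O(e^{2/3}\eps)$. \qed

\subsection{Proof of Theorem \ref{m.LT}(2)}

\begin{proposition}\label{p.points}
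Let $U=a_1+p^i\cO_C\subset\fm_C$, with $a_1\in\Cbar$. For every $m$ there are a field $K$ with $[K:C_0]=O(p^{3m/2})$ and a point $\alpha\in U\cap K$ such that $\fG_K$ acts on $H_\alpha[p^m]$ by scalars. The constant depends only on $U$.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to the Gauss point.}
Let $K_1=C_0(a_1)$, let $\cA=\cO_{K_1}\langle w\rangle$, and put $u=a_1+p^iw$. Let $k'$ be an algebraic closure of $k(\bar w)$, and let $C'\supset C$ be the field built from $k'$ as $C$ is from $k$. Embed $\cA$ in $\cO_{C'}$ by $w\mapsto[\bar w]$. This induces the Gauss valuation. The image $a$ of $u$ is transcendental over $C_0$, so it is not a CM point. We use the preceding notation for $a$ over $C'$. Take $X$ to be a basis of $T_pH_a$, and put $x^{(m)}=\theta_a(p^{-m}X)$.

Let $\cK'_m=\mathrm{Frac}(\cA)(x^{(m)})$, and let $\cK_m$ be the subfield fixed by the scalars in its Galois group. Both are discretely valued. Let $e_m$ be the absolute ramification index of $\cK_m$, and let $f_m$ be the inseparable degree of its residue field over $k(\bar w)$. As $\#\mathrm{PGL}_2(\ZZ/p^m)\le p^{3m}$, we have
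\[ e_mf_m\le[K_1:C_0]\,p^{3m}. \]

The normalization $\cA_m$ of $\cA$ in $\cK_m$ is finite over $\cA$, and the valuation singles out a component of its special fiber. At a general closed point of this component, the local ring is regular with parameters $\pi_1,\pi_2$ such that $p$ is a unit times $\pi_1^{e_m}$. Its completed quotient by $\pi_2$ is $\cO_K$ for a field $K\supset K_1$ with $[K:C_0]=e_m$. Let $\alpha$ be the image of $u$. The monodromy of $H[p^m]$ over the normal ring $\cA_m[1/p]$ is scalar, so $(K,\alpha)$ has the required Galois action. It remains to prove that $p^{3m/2}=O(f_m)$.

\emph{Step 2: the residue field of $k(X_1,X_2)\subset C'^\flat$ is larger than $k$.}
Let $E^\flat$ be the completed algebraic closure of $k(X_1,X_2)$. The sections $X_1,X_2$ of $\cO(1/2)$ are defined on the Fargues--Fontaine curve of $E^\flat$. Their determinant vanishes at a single closed point, whose preimage in the curve of $C'^\flat$ is $\infty$. Its residue field is a complete algebraically closed field $E$ with tilt $E^\flat$ and $C_0\subset E\subset C'$. The values of $X_1,X_2$ there span the Hodge line, so the Gross--Hopkins period of $a$ lies in $\PP^1(E)$. The period map is analytic and non-constant, so $a\in E$. Thus the residue field of $E^\flat$ contains $\bar w$, which proves the claim.

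Taking $q^{m_0}$-th roots for a large $m_0$, we obtain polynomials $h_1,h_2$ over $W(k)$ with the following properties. The values $h_1(x^{(m_0)})$ and $h_2(x^{(m_0)})$ have the same valuation, which is less than $v_0/2$. Their ratio $\zeta\in\cK'_{m_0}$ has residue $\bar\zeta\notin k$.

\emph{Step 3: charts.}
Let $m$ be large. Let $\cR$ and $\cR'$ be the completions of $(\cO_{\cK_m}/p)\otimes_kk'$ and $(\cO_{\cK'_m}/p)\otimes_kk'$ at the kernels of their natural maps to $k'$. By Cohen's theorem, $\cO_{\cK_m}/p\cong\kappa[\pi_1]/(\pi_1^{e_m})$, where $\kappa$ is the function field of a curve over $k$. Hence $\cR\cong k'[[\pi_1,\pi_2]]/(\pi_1^{e_m})$, and similarly for $\cR'$. With $x=x^{(m)}$ and $z_0$ given by multiplication, we obtain a chart of level $m$ over $k'$.

The element $\bar w$ is the $f_m$-th power of a separating element of $\kappa$. So, modulo $\pi_1$, the image of $w$ in $\cR$ is the constant $\bar w$ plus a unit times $\pi_2^{f_m}$. Lift it to $w(\pi)\in k'[[\pi]]$. As a power series in $\Delta$,
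\[ w\big(\pi(y_0)+(0,\Delta)\big)-w\big(\pi(y_0)\big) \]
has a unit coefficient in degree $f_m$. Given a rational $r$ with $0<f_mr<v_0$, we can thus choose $\Delta$ with $v(\Delta)=r$ at which this series has valuation at most $f_mr$.

Choose $y$ with $\pi(y)=\pi(y_0)+(0,\Delta)$. Since $\pi_1(y)=\pi_1(y_0)$, the first coordinates of $y$ and $y_0$ have the same valuation. So evaluation at $y$ gives a homomorphism $z_m:\cO_{\cK'_m}\to\Obar$ that preserves residues, and preserves valuations truncated at $v_0$. In particular $z_m(u)=0$ and $v(X(y))=v(X)$. By construction and Proposition \ref{p.schwarz},
\begin{equation}\label{e.both}
v\big(z_m(w)-\bar w\big)\le f_mr,\qquad d\big(X(y),\QQ_pX\big)=O(r^{-2/3}p^{-m}).
\end{equation}

\emph{Step 4: conclusion.}
Suppose $f_mp^{-3m/2}\to0$ along a subsequence. We can then choose $r=r_m$ so that both bounds in \eqref{e.both} tend to zero. After passing to a further subsequence, $X(y)$ converges to $bX$ for some $b\in\ZZ_p^\times$. Hence $z_m(x^{(m_0)})$, which is the image of $X(y)^{1/q^{m_0}}$, is eventually constant. So $z_m(\zeta)$ is eventually constant modulo elements of valuation at least $v_0/2$. In particular, $v(z_m(\zeta)-\bar\zeta)$ is bounded away from zero.

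Choose a nonzero polynomial $\Phi$ over $k$ with $\Phi(\bar w,\bar\zeta)=0$. The fixed element $\Phi(w,\zeta)$ of $\cO_{\cK'_{m_0}}/p$ has positive valuation. So the valuation of $\Phi(z_m(w),z_m(\zeta))$ is bounded away from zero, and hence so is that of $\Phi(z_m(w),\bar\zeta)$. Since $\bar\zeta$ is transcendental over $k$, the polynomial $\Phi(\cdot,\bar\zeta)$ over $k'$ is nonzero. Therefore $v(z_m(w)-\bar w)$ is bounded away from zero, contradicting \eqref{e.both}.
\end{proof}

By Lemma \ref{l.move}, the points of Proposition \ref{p.points} satisfy $\eps_K(\alpha)\le p^{2-m}$. So for each $n\geq2$ the set
\[ \big\{a\in\fm_C:\ [K:C_0]^{2/3-1/n}\,\eps_K(a)<1/n\text{ for some }K\big\} \]
is dense. It is also open, since each $\eps_K$ is continuous by Lemma \ref{l.nearby}. Here we use that $\iota$ identifies the Tate modules of nearby points, because $\theta_a(Y)$ is continuous and sufficiently small torsion points vanish. The intersection of these sets is therefore comeagre. The CM points are algebraic, and the algebraic points are meagre, since those of bounded degree form a closed set with empty interior. Removing them gives the required set, which is dense by Baire's theorem. \qed

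\end{document}
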